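# Uniform boundary observability of waves in locally periodic media up to the optimal frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet wave equation $\rho(x,x/\varepsilon)u_{tt}=\nabla\cdot A(x,x/\varepsilon)\nabla u$ in a bounded $C^2$ domain. We prove the boundary trace and boundary observability inequalities, uniformly in $\varepsilon$, for all waves built from eigenvalues $\lambda\le\delta\varepsilon^{-2}$. The observed part of the boundary need only satisfy the geometric control condition for the homogenized metric. The exponent $2$ is optimal. In dimension at least two, the best previous exponent was $4/3$. This determines the frequency range in J.-L. Lions' problem of uniform boundary controllability in homogenization.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected $C^2$ domain with **inward** unit normal $n$. Let $A(x,y)$ be a real symmetric matrix and $\rho(x,y)$ a real function, both $\mathbb Z^d$-periodic in $y$. We always assume (H1). We assume (H2) whenever gradients are restricted to $\partial\Omega$.

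**(H1)** $\Lambda^{-1}\le A\le\Lambda$ and $\Lambda^{-1}\le\rho\le\Lambda$. The map $x\mapsto(A,\rho)(x,\cdot)$ is $C^2$, with bounded derivatives, from $\mathbb R^d$ to the bounded Borel functions with the supremum norm.

**(H2)** $A$ is Hölder continuous on $\mathbb R^{2d}$.

Put $A_\varepsilon=A(x,x/\varepsilon)$, $\rho_\varepsilon=\rho(x,x/\varepsilon)$ and $L_\varepsilon=-\nabla\cdot A_\varepsilon\nabla$. Let $\phi_j$ be real Dirichlet eigenfunctions, orthonormal in $L^2(\rho_\varepsilon dx)$, with $L_\varepsilon\phi_j=\lambda_j\rho_\varepsilon\phi_j$ and $k_j=\sqrt{\lambda_j}$. Let $W_\varepsilon(\delta)$ be the space of waves
$$u(t,x)=\sum_{\lambda_j\le\delta\varepsilon^{-2}}\big(c_j^+e^{ik_jt}+c_j^-e^{-ik_jt}\big)\phi_j(x).$$
Their energy is
$$E(u)=\int_\Omega\rho_\varepsilon|u_t|^2+A_\varepsilon\nabla u\cdot\nabla\bar u=2\sum\lambda_j\big(|c_j^+|^2+|c_j^-|^2\big).$$

### 1.1. Previous results

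Birman and Suslina [BS] proved sharp norm-resolvent estimates in periodic homogenization. Borisov [Bo] obtained such estimates in $\mathbb R^d$ for a class of pencils with slow and fast variables that includes $L_\varepsilon-\lambda\rho_\varepsilon$. These results concern fixed $\lambda$. For waves one needs to know how far up the spectrum the homogenized medium governs the true one, including at a boundary.

The classical form of this question is Lions' problem [Li] of boundary controllability with cost independent of $\varepsilon$. By duality it asks for uniform inequalities
$$C^{-1}E(u)\le\int_0^T\!\!\int_\Gamma|n\cdot A_\varepsilon\nabla u|^2\le CE(u),\qquad\Gamma\subset\partial\Omega.\tag{1.1}$$
They fail without a spectral cutoff [ABR]. For a string with oscillating density, Castro and Zuazua found the optimal cutoff $\lambda\le\delta\varepsilon^{-2}$ [C, CZ]. In higher dimensions, boundary observability for periodic coefficients was known in the following ranges.

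| Source | Range |
|---|---|
| Lin–Shen [LS], with its erratum | $\lambda\lesssim\varepsilon^{-1/2}$ |
| Geng–Wang–Wang [GWW] | $\lambda\lesssim\varepsilon^{-1}$ |
| Huang–Zhuge [HZ] | $\lambda\lesssim\varepsilon^{-4/3}$ |

The eigenfunction estimate $\int_{\partial\Omega}|\nabla\phi_j|^2\asymp\lambda_j$ was proved by Kenig, Lin and Shen [KLS] for $\lambda_j\lesssim\varepsilon^{-1}$, and extended to $\varepsilon^{-4/3}$ in [HZ]. Lebeau [Le] reached $\delta\varepsilon^{-2}$ for *interior* observation, with a smooth oscillating density and a non-oscillating metric.

### 1.2. New results

Let $\hat A(x)$ be the homogenized matrix and $\hat\rho(x)$ the cell average of $\rho$. Write $X=(t,x)$, $\Xi=(\tau,\xi)$, $\Sigma=\mathbb R\times\partial\Omega$, and
$$p(X,\Xi)=\hat A(x)\xi\cdot\xi-\hat\rho(x)\tau^2,\qquad H_p=\partial_\Xi p\cdot\partial_X-\partial_Xp\cdot\partial_\Xi .$$
A *ray* is a maximal generalized bicharacteristic of $p/\hat\rho$ over $\mathbb R\times\overline\Omega$ with $\tau\neq0$, as defined in [BDL2]. It is a billiard trajectory of the homogenized metric, with gliding allowed. We include both one-sided limits at each reflection. A point of $\{p=0\}$ above $\Sigma$ is *nondiffractive* if the free $H_p$-orbit through it lies outside $\overline\Omega$ at arbitrarily small positive or negative times.

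Following [BLR], an open set $\Gamma\subset\partial\Omega$ satisfies the *geometric control condition* (GCC) in time $T_0$ if every ray has a nondiffractive point above $(0,T_0)\times\Gamma$. An open set $\omega\subset\Omega$ satisfies it if every ray passes above $(0,T_0)\times\omega$.

**Theorem 1.** Assume (H1) and (H2).

(a) There are $\delta,C>0$ such that for all $\varepsilon,T>0$ and $u\in W_\varepsilon(\delta)$,
$$\int_0^T\!\!\int_{\partial\Omega}|\nabla u|^2\le C(1+T)E(u).$$

(b) Let $\Gamma$ satisfy GCC in time $T_0$, and let $T>T_0$. There are $\delta,C>0$ such that (1.1) holds for all $\varepsilon>0$ and $u\in W_\varepsilon(\delta)$.

(c) The range is optimal up to the value of $\delta$. For $A=I$ and $\rho=1+\frac12\cos2\pi y_1$ there is $\delta_*$ such that the lower bound in (1.1) is not uniform on $W_\varepsilon(\delta_*)$, for any $\Omega$, $\Gamma$ and $T$.

If $A$ and $\rho$ do not depend on $x$, then $\Gamma=\partial\Omega$ satisfies GCC for every $T_0$ larger than the diameter of $\Omega$ in the homogenized metric. Indeed, a piece of a ray without nondiffractive points neither reflects nor glides, so it is a straight segment.

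The same proof extends Lebeau's theorem to oscillating matrices $A$ and to discontinuous media.

**Theorem 2.** Assume only (H1). Let $\omega$ satisfy GCC in time $T_0$, and let $T>T_0$. There are $\delta,C>0$ such that $E(u)\le C\int_0^T\int_\omega|u_t|^2$ for all $\varepsilon>0$ and $u\in W_\varepsilon(\delta)$.

**Corollary 3.** The following hold with $\delta,C>0$ independent of $\varepsilon$.

(i) In the setting of Theorem 1(b), consider $\rho_\varepsilon v_{tt}+L_\varepsilon v=0$ with $(v,\rho_\varepsilon v_t)|_{t=0}=(v_0,v_1)\in L^2\times H^{-1}$. There is a Dirichlet control $f\in L^2((0,T)\times\Gamma)$, with $\|f\|\le C(\|v_0\|_{L^2}+\|v_1\|_{H^{-1}})$, that brings every mode with $\lambda_j\le\delta\varepsilon^{-2}$ to rest at time $T$.

(ii) Under (H2), $\int_{\partial\Omega}|\nabla\phi_j|^2\le C\lambda_j$ for $\lambda_j\le\delta\varepsilon^{-2}$. If $\Gamma$ satisfies GCC, then also $\int_\Gamma|\nabla\phi_j|^2\ge C^{-1}\lambda_j$.

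(iii) If $\omega$ satisfies GCC, the Dirichlet resolvent satisfies
$$\|(L_\varepsilon-k^2\rho_\varepsilon-ik1_\omega)^{-1}\|_{L^2\to L^2}\le C/k\qquad\text{for }1\le k\le\sqrt\delta/\varepsilon .$$

Our results are for scalar equations, and $\delta$ is not explicit.

### 1.3. Method

At frequency $k$, dispersion typically causes a phase error of order $\varepsilon^2k^3$ per unit time. Beyond $\lambda=\varepsilon^{-4/3}$, the true wave therefore need not be close to the homogenized wave. We compare the two only on the scale of one wavelength $h=1/k$.

The first ingredient is a half-space inequality (Lemma 4), proved with Bloch-type waves. It has no homogenization error term. It controls the energy near $\partial\Omega$ by a weak norm of the boundary flux.

The second is a Green identity between $u$ and its translates by lattice vectors of length comparable to $h$. The use of lattice translations in Rellich estimates goes back to Kenig and Shen [KS]. We pass to the limit using measures on blow-ups, in the spirit of Alberti and Müller [AM]. This yields the transport equation of Gérard and Leichtnam [GL], from which both inequalities in (1.1) follow.

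### 1.4. Results we use

Besides standard elliptic theory, we use three facts.

**(F1) Qualitative homogenization** [MT]. Let $\Phi(x,y)=I+\nabla_y\chi(x,y)$, where $\chi$ is the periodic corrector. Then $\hat A=\int_{\mathbb T^d}\Phi^TA\Phi$ is $C^2$. The cell equation gives
$$\partial_{x_i}\hat A=\int_{\mathbb T^d}\Phi^T(\partial_{x_i}A)\Phi .\tag{1.2}$$
Fix $x$, let $\eta\to0$, and let $A^\eta(y)=A(x,y_\eta+y/\eta)+o(1)$ locally uniformly, with arbitrary shifts $y_\eta$. Suppose that on an open set $v_\eta\rightharpoonup v$ in $H^1_{loc}$ and $\nabla\cdot A^\eta\nabla v_\eta$ is bounded in $L^2_{loc}$. Then $A^\eta\nabla v_\eta\rightharpoonup\hat A(x)\nabla v$. If $v$ is smooth, also
$$\nabla v_\eta-\Phi(x,y_\eta+y/\eta)\nabla v\to0\quad\text{in }L^2_{loc}.\tag{1.3}$$
Convergence of fluxes likewise holds for $A_\varepsilon$, with limit $\hat A(\cdot)$.

**(F2) Boundary Lipschitz estimate** ([AL] in the periodic case, [NSX] in general). Assume (H2). Let $x_0\in\partial\Omega$, $R\le1$ and $D_R=\Omega\cap B(x_0,R)$. If $v=0$ on $\partial\Omega\cap B(x_0,R)$, then, uniformly in $\varepsilon$,
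$$|\nabla v(x_0)|\le CR^{-d/2}\|\nabla v\|_{L^2(D_R)}+CR\|L_\varepsilon v\|_{L^\infty(D_R)}.$$

**(F3) Propagation of supports** (Burq, Dehman and Le Rousseau [BDL2]). Put
$$\mathcal C=\{p=0,\ \tfrac12\le\tau\le2\},\qquad\mathcal C_\partial=\{X\in\Sigma,\ n\cdot\hat A\xi=0,\ p\le0,\ \tfrac12\le\tau\le2\}.$$
On $\mathcal C_\partial$ define $\kappa=(-p/(n\cdot\hat An))^{1/2}$ and
$$Ja=\frac{a(X,\tau,\xi+\kappa n)-a(X,\tau,\xi-\kappa n)}{2\kappa},$$
with $Ja=n\cdot\nabla_\xi a$ when $\kappa=0$. Let $\mu$ and $\nu$ be nonnegative Radon measures on $\mathcal C\cap\{x\in\overline\Omega\}$ and on $\mathcal C_\partial$, respectively. If
$$\int H_pa\,d\mu=-\int Ja\,d\nu\qquad\text{for all }a\in C_c^\infty(\mathbb R^{2d+2}),\tag{1.4}$$
then $\operatorname{supp}\mu$ is a union of rays. The normalization in [BDL2] differs only by positive continuous factors in $\mu$ and $\nu$.

**Conventions.** Functions in $H^1_0(\Omega)$ are extended by zero. Pairings $\langle\cdot,\cdot\rangle$ are bilinear, unlabelled norms $\|\cdot\|$ are $L^2$ norms, and $\langle z\rangle=(1+|z|^2)^{1/2}$. We put $r(x)=\operatorname{dist}(x,\partial\Omega)$ and write $\partial$ for the space-time gradient. By rescaling time we may assume that all $k_j\ge1$, for every $\varepsilon$ and for the homogenized problem.

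## 2. A half-space inequality

**Lemma 4.** Let $A(y),\rho(y)$ be periodic and satisfy (H1). Let $P=-\nabla\cdot A(x/\eta)\nabla-\rho(x/\eta)$ on $\mathbb R^d$. There are $\eta_0,C>0$, depending only on $d$ and $\Lambda$, with the following property. If $0<\eta\le\eta_0$, $\ell$ is affine with $|\nabla\ell|=1$, and $u\in H^1(\mathbb R^d)$ vanishes on $\{\ell<0\}$, then
$$\int\langle\ell\rangle^{-6}\big(|u|^2+|\nabla u|^2\big)\le C\|Pu\|^2_{H^{-1}(\mathbb R^d)}.$$

*Proof.* **Step 1: an exact symbol.** Put $K=2\Lambda$ and $\tilde\nabla=\nabla_y+i\eta\xi$. For $|\xi|\le2K$ and small $\eta$, the Lax–Milgram lemma gives a unique mean-zero $\psi_\xi\in H^1(\mathbb T^d)$ such that
$$\int A(i\xi+\tilde\nabla\psi_\xi)\cdot\overline{\tilde\nabla\zeta}=\eta\int\rho(1+\eta\psi_\xi)\bar\zeta\qquad\text{for all mean-zero }\zeta\in H^1(\mathbb T^d).$$
This problem is uniformly coercive and polynomial in $(\eta,\xi)$. So $\psi_\xi$ is smooth in $(\eta,\xi)$ with values in $H^1$, including at $\eta=0$. Each derivative is bounded in terms of $d$ and $\Lambda$. The equation says that
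$$P\big[e^{ix\cdot\xi}(1+\eta\psi_\xi(x/\eta))\big]=\sigma(\xi)e^{ix\cdot\xi},\tag{2.1}$$
where
$$\sigma(\xi)=\int_{\mathbb T^d}A(i\xi+\tilde\nabla\psi_\xi)\cdot\overline{(i\xi+\tilde\nabla\psi_\xi)}-\rho|1+\eta\psi_\xi|^2 .$$
The function $\sigma$ is real, and at $\eta=0$ it equals $\hat A\xi\cdot\xi-\hat\rho$. For small $\eta$, therefore, $\nabla^2\sigma\ge\Lambda^{-1}$ on $B_K$ and $\sigma>0$ on $\partial B_K$.

**Step 2: reduction to a Fourier multiplier.** Let $F=Pu$, $D=-i\nabla$ and $w=1_{B_K}(D)u$. Define
$$Sw(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}\psi_\xi(x/\eta)\hat w(\xi)\,d\xi .$$
Insert a cutoff in $C_c^\infty(B_{2K})$ equal to $1$ on $B_K$. Then $Sw(x)=\int\mathcal K(x/\eta,x-x')w(x')\,dx'$. Integration by parts in $\xi$ gives, for every $N$,
$$|\mathcal K(y,z)|+|\nabla_{y,z}\mathcal K(y,z)|\le b_N(y)\langle z\rangle^{-N},\qquad\|b_N\|_{L^2(\mathbb T^d)}\le C_N .$$
The function $b_N(x/\eta)$ has bounded $L^2$ norm on each unit cube. Summing over cubes with Young's inequality, we get $Sw\in H^1(\mathbb R^d)$ and
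$$\|\langle\ell\rangle^{-3}Sw\|\le C\|\langle\ell\rangle^{-3}w\|.\tag{2.2}$$

Since $\psi_\xi$ has mean zero, the Fourier transform of $Sw$ is supported in the balls $2\pi m/\eta+\overline B_K$ with $m\in\mathbb Z^d\setminus\{0\}$. For small $\eta$ these miss $B_K$. Hence $v=u-w-\eta Sw$ satisfies $\hat v=0$ on $B_K$. By the choice of $K$, this gives $\langle Pv,\bar v\rangle\ge c\|v\|_{H^1}^2$.

By (2.1), $Pv=F-\sigma(D)w$. The term $\sigma(D)w$ has Fourier support in $\overline B_K$, so it is orthogonal to $v$. Testing with $\bar v$ bounds $v$, and the equation then bounds $\sigma(D)w$:
$$\|v\|_{H^1}+\|\sigma(D)w\|\le C\|F\|_{H^{-1}}.\tag{2.3}$$

**Step 3: an ordinary differential equation.** Choose orthonormal coordinates with $\ell=x_d$, and fix $|\xi'|<K$. The function $f(\xi_d)=\sigma(\xi',\xi_d)$ is defined on the interval where $|\xi|\le K$. It is positive at the endpoints, and $f''\ge\Lambda^{-1}$.

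Either $f$ has two distinct zeros $a,b$, or $f\ge0$. In the second case let $a=b$ be its minimum point. The interpolation remainder formula in the first case, and Taylor's formula in the second, give
$$|f(\xi_d)|\ge(2\Lambda)^{-1}|\xi_d-a|\,|\xi_d-b|.$$
Let $W(x_d)$ be the partial Fourier transform of $w$ at $\xi'$. Then $H=(D_d-a)(D_d-b)W$ satisfies $\|H\|\le2\Lambda\|\sigma(\xi',D_d)W\|$.

Since $|a|,|b|\le K$, interpolation on $(-1,0)$ gives
$$|W(0)|+|W'(0)|\le C\big(\|W\|_{L^2(-1,0)}+\|H\|\big).$$
Since $a$ and $b$ are *real*, integrating the two first-order factors in turn gives
$$|W(x_d)|\le C\langle x_d\rangle^{3/2}\big(\|W\|_{L^2(-1,0)}+\|H\|\big).$$
By Plancherel's theorem in $\xi'$ and (2.3),
$$\|\langle\ell\rangle^{-3}w\|\le C\|w\|_{L^2(-1<\ell<0)}+C\|F\|_{H^{-1}}.$$

On $\{\ell<0\}$ we have $w=-\eta Sw-v$. By (2.2) and (2.3), the first term on the right is at most $C\eta\|\langle\ell\rangle^{-3}w\|+C\|F\|_{H^{-1}}$. For small $\eta$ we absorb the part containing $w$. Then (2.2) and (2.3) give $\|\langle\ell\rangle^{-3}u\|\le C\|F\|_{H^{-1}}$. Testing $Pu=F$ with $\langle\ell\rangle^{-6}\bar u$ gives the gradient bound. ∎

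## 3. Energy near the boundary

For $0<h\le1$, let $\|v\|_{1,h}^2=\|v\|^2+\|h\nabla v\|^2$ on $\mathbb R^d$, with dual norm $\|\cdot\|_{-1,h}$. Operators now act on zero extensions, in all of $\mathbb R^d$.

**Lemma 5.** There is $\eta_1>0$ with the following property. Let $h\le1$, $\varepsilon\le\eta_1h$, $\tau\in[\frac14,4]$ and $P=h^2L_\varepsilon-\tau^2\rho_\varepsilon$. Then for $u\in H_0^1(\Omega)$,
$$\int\langle r/h\rangle^{-6}\big(|u|^2+|h\nabla u|^2\big)\le C\|Pu\|_{-1,h}^2+Ch\|u\|_{1,h}^2 .$$

*Proof.* The region $r\ge\sqrt h$ contributes at most $h^3\|u\|_{1,h}^2$.

Take a maximal $\sqrt h$-separated set $\{x_j\}\subset\partial\Omega$. Take cutoffs $\chi_j$ equal to $1$ on $B(x_j,2\sqrt h)$, supported in $B_j=B(x_j,3\sqrt h)$, with $|h\nabla\chi_j|\le C\sqrt h$. The smaller balls cover $\{r<\sqrt h\}$, and the $B_j$ have bounded overlap.

Since $\partial\Omega$ is $C^2$, we have $|r(x)-n(x_j)\cdot(x-x_j)|\le C_0h$ on $\Omega\cap B_j$. On this set, $\ell_j=n(x_j)\cdot(x-x_j)/h+C_0$ therefore satisfies
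$$0\le\ell_j\le r/h+2C_0 .$$

Let $P_j$ be $P$ with the slow variable frozen at $x_j$. On $B_j$ the coefficients change by $O(\sqrt h)$. From
$$P_j(\chi_ju)=\chi_jPu+[P,\chi_j]u+(P_j-P)(\chi_ju)$$
we obtain
$$\|P_j(\chi_ju)\|^2_{-1,h}\le C\|\chi_jPu\|_{-1,h}^2+Ch\int_{B_j}\big(|u|^2+|h\nabla u|^2\big).$$
Writing $Pu=F_0+h\nabla\cdot F_1$ with minimal $L^2$ norm shows that $\sum_j\|\chi_jPu\|^2_{-1,h}\le C\|Pu\|^2_{-1,h}$. Apply Lemma 4, rescaled by $h$, to each $\chi_ju$ and sum. ∎

Let $V_{\varepsilon,h}$ be the finite-dimensional space of waves
$$u=\sum_{1/2\le hk_j\le2}c_je^{ik_jt}\phi_j,\qquad\|u\|_V^2=\sum|c_j|^2 .$$
Time translations are isometries of this space, and $h\partial_t$ has norm at most $2$ on it. Put
$$e(u)=|u|^2+|h\partial u|^2,\qquad M(\varepsilon,h)=\max_{\|u\|_V\le1}\ \frac1h\int_0^1\!\!\int_{r<h}e(u).$$
We have $\int e(u)\,dx\le C\|u\|_V^2$ at each time, so $M\le C/h$.

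The distribution $G=h^2(\rho_\varepsilon\partial_t^2+L_\varepsilon)u$ is supported on $\Sigma$. It annihilates compactly supported $H^1$ functions with zero trace on $\Sigma$. Under (H2), $G=-h^2(n\cdot A_\varepsilon\nabla u)\,dS$.

Fix a Schwartz function $\gamma$ with $|\gamma|\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\gamma\subset[-\frac14,\frac14]$.

**Lemma 6.** If $h\le1$, $\varepsilon\le\eta_1h$ and $u\in V_{\varepsilon,h}$, then
$$\sup_{t_0}\frac1h\int_{t_0}^{t_0+1}\!\!\int\langle r/h\rangle^{-6}e(u)\le C\big(1+M(\varepsilon,h)\big)\|u\|_V^2 .$$

*Proof.* We have $\langle G(t),\psi\rangle=\langle G(t),(1-r/h)_+\psi\rangle$. Hence
$$\|G(t)\|_{-1,h}^2\le C\int_{r<h}\big(e(u)+e(h\partial_tu)\big),$$
and $\int|\gamma|^2\|G\|_{-1,h}^2\,dt\le ChM\|u\|_V^2$. Moreover,
$$h^2(\rho_\varepsilon\partial_t^2+L_\varepsilon)(\gamma u)=\gamma G+h\rho_\varepsilon(2\gamma'hu_t+h\gamma''u).$$
The time frequencies of $\gamma u$ lie in $[\frac1{4h},\frac4h]$. Take the Fourier transform in $t$, apply Lemma 5, and use Plancherel's theorem. This bounds the terms $|u|^2+|h\nabla u|^2$ for $t_0=0$. Apply the same bound to $h\partial_tu$ and to time translates. ∎

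## 4. The transport equation

We consider sequences and omit their index.

**Proposition 7.** Let $h\to0$ and $\eta=\varepsilon/h\to0$. Let $u\in V_{\varepsilon,h}$ satisfy $0<\|u\|_V\le1$ and
$$\sup_{t_0}\int_{t_0}^{t_0+1}\!\!\int\langle r/h\rangle^{-6}e(u)\le Ch.\tag{4.1}$$
Along a subsequence there are measures $\mu,\nu$ as in (F3) that satisfy (1.4) and have the following properties.

(i) $|u|^2dX$ and $|hu_t|^2dX$ converge vaguely to the projections of $\mu$ and $\tau^2\mu$ onto the $X$ variable.

(ii) If $\nu=0$, then $h^{-1}\int_0^1\int_{r<h}e(u)\to0$.

(iii) Assume (H2). If $h\,n\cdot A_\varepsilon\nabla u\to0$ in $L^2_{loc}(O)$ for an open set $O\subset\Sigma$, then $\nu=0$ above $O$.

No rate is assumed for $\eta\to0$. This is why the theorems reach $\delta\varepsilon^{-2}$.

*Proof.* Put $\mathbf A=\operatorname{diag}(-\rho_\varepsilon,A_\varepsilon)$ and $\hat{\mathbf A}=\operatorname{diag}(-\hat\rho,\hat A)$. Then $G=-h^2\partial\cdot\mathbf A\partial u$ and $p=\hat{\mathbf A}\Xi\cdot\Xi$.

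### Step 1. Measures on blow-ups

Write $Y=(s,y)$. Let $\mathcal H$ be the Hilbert space with squared norm $\int\langle Y\rangle^{-d-8}(|U|^2+|\partial U|^2)\,dY$. Its closed unit ball $\mathcal B$ is compact and metrizable in the weak topology. Define
$$m(X)=\|u(X+h\,\cdot)\|_{\mathcal H}^2>0,\qquad U_X=m(X)^{-1/2}u(X+h\,\cdot)\in\mathcal B .$$
For every bounded interval $I$,
$$\int_{I\times\mathbb R^d}m\,dX\le C,\qquad\int_{I\times\mathbb R^d}\langle r/h\rangle^{-6}m\,dX\le Ch,\qquad\int_{I\times\partial\Omega}m\,dS\le C.\tag{4.2}$$
The first bound is Fubini's theorem. The second follows from (4.1) and $\langle r(x)/h\rangle^{-6}\le C\langle y\rangle^6\langle r(x+hy)/h\rangle^{-6}$. The third follows from (4.1) and
$$\int_{I\times\partial\Omega}\Big\langle\frac{X'-X}h\Big\rangle^{-d-8}dS(X)\le Ch^d\langle r(x')/h\rangle^{-6}\langle\operatorname{dist}(t',I)\rangle^{-2}.$$
By the second bound, the set $\{t\in I,\ r<h^{11/12}\}$ has $m\,dX$-measure $O(h^{1/2})$.

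We treat two cases in parallel:

- *Interior:* $X$ ranges over $\{r\ge h^{11/12}\}$, with measure $dX$.
- *Boundary:* $X$ ranges over $\Sigma$, with measure $dS$.

Push forward $m\,dX$, respectively $m\,dS$, under $X\mapsto(X,U_X)$. Along a subsequence the resulting measures converge vaguely on $\mathbb R^{1+d}\times\mathcal B$. In each case call the limit $\Pi$. Disintegrate $\Pi$ over its $X$-marginal $\pi$, and write $\mathbb E_X$ for the conditional expectation.

A *blow-up sequence* is a sequence $(X_h,U_h)$ with $U_h=U_{X_h}$ that converges, along some subsequence of $h$, to a pair $(X,U)$. The set $\mathcal Z$ of such limits is closed and contains $\operatorname{supp}\Pi$. We use the following rule.

**Limit rule.** Suppose functions $q_h$ satisfy $q_h(X_h)/m(X_h)\to Q(X,U)$ along every blow-up sequence. Then $\int\varphi q_h\to\int\varphi\,\mathbb E_XQ\,d\pi$ for all $\varphi\in C_c(\mathbb R^{1+d})$.

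To prove it, note that $Q$ is continuous on $\mathcal Z$ by a diagonal argument. Extend $Q$ continuously to $\mathbb R^{1+d}\times\mathcal B$. By compactness of $\mathcal B$, the difference $q_h(X)/m(X)-Q(X,U_X)$ tends to zero locally uniformly in $X$. The rule now follows from vague convergence.

### Step 2. The blow-up limits

Consider a blow-up sequence, and let $\mathbf A_h=\operatorname{diag}(-\rho_h,A_h)$ denote $\mathbf A(x_h+hy)$. The matrices $A_h$ have the form required in (F1), with shifts $x_h/\varepsilon$. Also $\rho_h\rightharpoonup\hat\rho(x)$ weakly-$*$.

The time frequencies of $U_h$ lie in $[\frac12,2]$. So each $\partial_s^jU_h$ is the convolution in $s$ of $U_h$ with a fixed Schwartz function, and is bounded in $\mathcal H$. Consequently $\partial_s^jU_h\to\partial_s^jU$ in $L^2_{loc}(\mathbb R^d)$, with bounded $H^1_{loc}$ norms, locally uniformly in $s$. We may therefore apply (F1) for each fixed $s$ and integrate in $s$.

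*Interior case.* The limit solves the constant-coefficient equation
$$\partial\cdot\hat{\mathbf A}(x)\partial U=0\tag{4.3}$$
on $\mathbb R^{1+d}$. Its Fourier transform is supported in the compact fibre $\mathcal C_X$. Thus $U$ is real analytic, with uniform polynomial bounds on each derivative. The fluxes converge weakly, and (1.3) holds.

*Boundary case.* The rescaled domains converge locally to $\{n\cdot y>0\}$, where $n=n(x)$. The limit $U$ solves (4.3) there and vanishes on the other side of the hyperplane $T_X\Sigma=\{n\cdot y=0\}$. Let
$$\tilde U(s,y)=U(s,y)-U\Big(s,\ y-2\frac{n\cdot y}{n\cdot\hat An}\hat An\Big)$$
be its odd reflection. This solves (4.3) everywhere, so it has the Fourier support, analyticity and bounds just described. Put $g=n\cdot\hat A\nabla\tilde U$ on $T_X\Sigma$. If $g=0$, then $\tilde U$ has zero Cauchy data on a noncharacteristic hyperplane, and so $U=0$.

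The fluxes are bounded in $L^2_{loc}$ and converge weakly off the hyperplane. Hence they converge weakly in $L^2_{loc}(\mathbb R^{1+d})$, and
$$G_h:=-\partial\cdot\mathbf A_h\partial U_h\rightharpoonup-g\,dS\quad\text{in }H^{-1}_{loc}.\tag{4.4}$$
For $\theta\in C_c^\infty$, testing the equation with $\theta\bar U_h$ gives
$$\int\theta A_h\nabla U_h\cdot\nabla\bar U_h=-\int\bar U_h\big(A_h\nabla U_h\cdot\nabla\theta+\theta\rho_h\partial_s^2U_h\big)\longrightarrow\int\theta\hat A\nabla U\cdot\nabla\bar U .\tag{4.5}$$

We claim that for any vectors $Z_h\to Z$,
$$\langle\bar G_h,\theta\,U_h(\cdot+Z_h)\rangle\to-\int_{T_X\Sigma}\theta(Y)\,U(Y+Z)\,\overline{g(Y)}\,dS(Y).\tag{4.6}$$
By (4.4), it suffices to show $\langle\bar G_h,R_h\rangle\to0$ for $R_h=\theta\,(U_h(\cdot+Z_h)-U(\cdot+Z))$. Fix $\alpha>0$. For small $h$ the pairing is unchanged if we multiply $R_h$ by a cutoff that equals $1$ near the hyperplane and is supported in $\{|n\cdot y|<\alpha\}$. Since $R_h\to0$ in $L^2$,
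$$\limsup_h|\langle\bar G_h,R_h\rangle|\le C\limsup_h\|\partial R_h\|_{L^2(|n\cdot y|<\alpha)}.$$
By (4.5) and the strong convergence of $\partial_sU_h$, the energy does not concentrate on any hyperplane. So the right side tends to zero with $\alpha$, which proves (4.6).

### Step 3. Stationarity and the measures $\mu,\nu$

For $\psi_1,\psi_2\in C_c^\infty$, consider the smooth function
$$q(X)=\langle u(X+h\,\cdot),\psi_1\rangle\,\langle\bar u(X+h\,\cdot),\psi_2\rangle .$$
It satisfies $|q|\le Cm$. Let $W$ be a compactly supported $C^1$ vector field, tangent to $\Sigma$ in the boundary case. Integration by parts on $\mathbb R^{1+d}$ or on $\Sigma$ gives
$$\int W\cdot h\partial q=-h\int q\operatorname{div}W\to0 .$$
Apply the limit rule to $h\partial q$. In the interior case the set $\{r<h^{11/12}\}$ is negligible, because $|h\partial q|\le Cm$.

Now let $\psi_1,\psi_2$ range over a countable dense set. For $\pi$-almost every $X$, we find that $\mathbb E_X[U(Y_1)\overline{U(Y_2)}]$ is invariant under simultaneous translation of $Y_1$ and $Y_2$. This holds for all translations in the interior case, and for translations in $T_X\Sigma$ in the boundary case.

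In the interior case, Bochner's theorem gives a measure $\mu_X\ge0$ with
$$\mathbb E_X\big[U(Y_1)\overline{U(Y_2)}\big]=\int e^{i(Y_1-Y_2)\cdot\Xi}\,d\mu_X(\Xi).\tag{4.7}$$
It is supported in $\mathcal C_X$ and has uniformly bounded mass. Put $\mu=\pi(dX)\mu_X(d\Xi)$.

In the boundary case, identify the dual of $T_X\Sigma$ with $\{n\cdot\hat A\xi=0\}$. The Fourier support of $g$ lies in the projection of $\mathcal C_X$ along $(0,n)$, which is the fibre of $\mathcal C_\partial$. Bochner's theorem gives $\nu_X\ge0$ on that fibre with
$$\mathbb E_X\big[g(Y_1)\overline{g(Y_2)}\big]=(n\cdot\hat An)\int e^{i(Y_1-Y_2)\cdot\Xi}\,d\nu_X(\Xi).\tag{4.8}$$
Put $\nu=\pi(dX)\nu_X(d\Xi)$. For $Y\in T_X\Sigma$ and any $Z=(z_0,z)$, we then have
$$\mathbb E_X\big[\tilde U(Y+Z)\overline{g(Y)}\big]=F_X(Z):=\int e^{iZ\cdot\Xi}\,\frac{\sin(\kappa\,n\cdot z)}{\kappa}\,d\nu_X(\Xi).\tag{4.9}$$
Indeed, both sides are analytic solutions of (4.3) in $Z$. They vanish on $T_X\Sigma$, and by (4.8) they have the same conormal derivative there. Note that $\overline{F_X(-Z)}=-F_X(Z)$.

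### Step 4. The Green identity

Fix $Z=(z_0,z)$ and a real $\varphi\in C_c^\infty(\mathbb R^{1+d})$. Choose $z_h\in\eta\mathbb Z^d$ with $z_h\to z$, and put $Z_h=(z_0,z_h)$. Let $v$, $G'$ and $\mathbf A'$ be $u$, $G$ and $\mathbf A$ evaluated at $X+hZ_h$.

Since $hz_h\in\varepsilon\mathbb Z^d$, this translation does not affect the fast variable. Thus, uniformly,
$$h^{-1}(\mathbf A'-\mathbf A)=\big(z\cdot\nabla_x\operatorname{diag}(-\rho,A)\big)(x,x/\varepsilon)+o(1),$$
where $\nabla_x$ acts on the slow variable only. By symmetry of $\mathbf A$,
$$\frac1h\langle G',\varphi\bar u\rangle-\frac1h\langle\bar G,\varphi v\rangle=\int\big(\partial\varphi\cdot b_1+\varphi\,b_0\big)\,dX,\tag{4.10}$$
where
$$b_1=\bar u\,\mathbf A'h\partial v-v\,\mathbf Ah\partial\bar u,\qquad b_0=\frac{\mathbf A'-\mathbf A}h\,h\partial v\cdot h\partial\bar u .$$

*The right side.* The $b_i$ are bounded in $L^1_{loc}$. With an error $O(h)$, we may replace $b_i$ by $q_i(X)=\int\theta(Y)b_i(X+hY)\,dY$, where $\theta\in C_c^\infty$ has integral one. Since $|q_i|\le Cm$, we may discard $\{r<h^{11/12}\}$.

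Along an interior blow-up sequence, Step 2 gives
$$q_1/m\to\int\theta\,\big[\bar U\,\hat{\mathbf A}\partial U(\cdot+Z)-U(\cdot+Z)\,\hat{\mathbf A}\partial\bar U\big],$$
$$q_0/m\to\int\theta\,(z\cdot\nabla_x\hat{\mathbf A})\,\partial U(\cdot+Z)\cdot\partial\bar U .$$
The first limit, and the time part of the second, pair a weakly convergent factor with strongly convergent ones. The spatial part of the second follows from (1.3) and (1.2). Here both gradients carry the same oscillating matrix $\Phi$, because $z_h/\eta\in\mathbb Z^d$.

Put $a=\varphi(X)e^{iZ\cdot\Xi}$. By the limit rule and (4.7), the right side of (4.10) tends to
$$\int\big(i\,\partial\varphi\cdot\partial_\Xi p+\varphi\,z\cdot\nabla_xp\big)e^{iZ\cdot\Xi}\,d\mu=i\int H_pa\,d\mu .\tag{4.11}$$

*The left side.* Now take a radial $\theta\in C_c^\infty(\mathbb R^{1+d})$. Let $\Theta(c)$ be its integral over a hyperplane at distance $c$ from the origin, and normalize so that $\Theta(0)=1$. Set
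$$\varphi_h(X')=h^{-d}\int_\Sigma\varphi(X)\,\theta\Big(\frac{X'-X}h\Big)dS(X).$$
After magnification by $1/h$, the surface $\Sigma$ converges to its tangent planes, uniformly in the base point. Therefore
$$\varphi_h=\varphi\,\Theta(r/h)+\psi_h,\qquad\|\psi_h\|_\infty+\|h\partial\psi_h\|_\infty\to0,$$
with $\psi_h$ supported in a bounded part of $\{r\le Ch\}$.

By (4.1), the integrals of $e(u)$ and $e(v)$ over that set are $O(h)$. Hence
$$\langle\bar G,\psi_hv\rangle=\int\mathbf Ah\partial\bar u\cdot h\partial(\psi_hv)=o(h).$$
Also, $\varphi\,\Theta(r/h)$ and $\varphi$ agree on $\Sigma$. It follows that
$$\frac1h\langle\bar G,\varphi v\rangle=\int_\Sigma\varphi(X)\,h^{-d-1}\Big\langle\bar G,\theta\Big(\frac{\cdot-X}h\Big)v\Big\rangle\,dS(X)+o(1).$$
At $X=X_h$, the factor multiplying $\varphi$ equals $m(X_h)$ times the left side of (4.6). Since $U=1_{\{n\cdot y>0\}}\tilde U$, the limit rule and (4.9) give
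$$\frac1h\langle\bar G,\varphi v\rangle\to-\int_\Sigma\varphi\,1_{\{n\cdot z>0\}}F_X(Z)\,d\pi .$$

For the other term, translate by $-hZ_h$ and take complex conjugates. The resulting shift of $\varphi$ is absorbed into $\psi_h$. We get
$$\frac1h\langle G',\varphi\bar u\rangle\to-\int_\Sigma\varphi\,1_{\{n\cdot z<0\}}\overline{F_X(-Z)}\,d\pi=\int_\Sigma\varphi\,1_{\{n\cdot z<0\}}F_X(Z)\,d\pi .$$
Since $F_X(Z)=0$ when $n\cdot z=0$, the left side of (4.10) tends to
$$\int_\Sigma\varphi F_X(Z)\,d\pi=-i\int Ja\,d\nu .$$
Together with (4.11), this proves (1.4) for $a=\varphi(X)e^{iZ\cdot\Xi}$. Linearity and Fourier inversion in $\Xi$ give (1.4) for all $a\in C_c^\infty$.

### Step 5. Properties (i)–(iii)

For (i), average $|u|^2$ and $|hu_t|^2$ on scale $h$ as in Step 4. Then use the strong convergence of $U_h$ and $\partial_sU_h$, the limit rule, and (4.7). In particular, $\mu$ is supported above $\overline\Omega$.

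For (ii), suppose $\nu=0$. By (4.8), $g=0$, and hence $U=0$, almost everywhere for the boundary measure $\Pi$. Choose $0\le\theta\in C_c^\infty$ equal to $1$ on $B_2$, and put
$$q(X)=\int\theta(Y)\big(|u|^2+|hu_t|^2+h^2A_\varepsilon\nabla u\cdot\nabla\bar u\big)(X+hY)\,dY .$$
By (4.5) and the limit rule, $q\to0$ in $L^1_{loc}(\Sigma)$. By Fubini's theorem,
$$\frac1h\int_0^1\!\!\int_{r<h}e(u)\le C\int_{[-1,2]\times\partial\Omega}q\,dS\to0 .$$

For (iii), take $\psi\in C_c^\infty$ and put $q(X)=|h^{-d-1}\langle G,\psi((\cdot-X)/h)\rangle|^2$. By the Cauchy–Schwarz inequality,
$$q(X)\le Ch^{-d}\int_{\Sigma\cap B(X,Ch)}|h\,n\cdot A_\varepsilon\nabla u|^2\,dS,$$
so $q\to0$ in $L^1_{loc}(O)$. By (4.4) and the limit rule, $\mathbb E_X|\int g\psi\,dS|^2=0$ for $\pi$-almost every $X\in O$. Letting $\psi$ range over a countable dense set gives $\nu_X=0$ for $\pi$-almost every $X\in O$. ∎

## 5. The upper bound

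**Proposition 8.** There are $\eta_2\in(0,\eta_1]$ and $C$ such that $M(\varepsilon,h)\le C$ whenever $h\le1$ and $\varepsilon\le\eta_2h$.

*Proof.* Otherwise there is a sequence with $\varepsilon/h\to0$ and $M\to\infty$. Since $M\le C/h$, also $h\to0$. Choose $u\in V_{\varepsilon,h}$ with
$$\|u\|_V^2=\frac1M,\qquad\frac1h\int_0^1\!\!\int_{r<h}e(u)=1 .$$
Lemma 6 gives (4.1), so Proposition 7 applies. By (i), $\mu=0$.

Let $N$ be a smooth vector field with $N\cdot n>0$ on $\partial\Omega$. In (1.4) take $a=\varphi(X)N(x)\cdot\xi$, cut off for large $\Xi$. This gives $\int\varphi\,N\cdot n\,d\nu=0$ for every $\varphi$, so $\nu=0$. Now (ii) contradicts the normalization. ∎

**Proof of Theorem 1(a).** First let $u\in V_{\varepsilon,h}$, with $h\le1$ and $\varepsilon\le\eta_2h$. The waves $v_j=(h\partial_t)^{2j}u$ lie in $V_{\varepsilon,h}$ and satisfy $h^2L_\varepsilon v_j=-\rho_\varepsilon v_{j+1}$.

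Fix $t$ and $x_0\in\partial\Omega$. On balls of radius comparable to $h$, the local De Giorgi–Moser estimates bound the averaged $L^{q'}$ norm of $v_j$ by the averaged $L^2$ norm of $v_j$ and $L^q$ norm of $v_{j+1}$ on a larger ball. This is valid for $2\le q\le q'\le\infty$ with $1/q-1/q'<2/d$. After $d$ steps,
$$\|v_1\|^2_{L^\infty(D_{h/2})}\le Ch^{-d}\sum_{j=1}^{d+1}\|v_j\|^2_{L^2(D_h)}.$$
By (F2) with $R=h/2$,
$$|h\nabla u(t,x_0)|^2\le Ch^{-d}\sum_{j=0}^{d+1}\int_{D_h}e(v_j)\,dx .$$
Integrate in $t$ and $x_0$ and use Proposition 8. Since $E(u)\asymp h^{-2}\|u\|_V^2$,
$$\sup_{t_0}\int_{t_0}^{t_0+1}\!\!\int_{\partial\Omega}|\nabla u|^2\le CE(u).\tag{5.1}$$
By conjugation, the same holds for negative frequencies.

Choose a real $\beta\in C_c^\infty((\frac12,2))$ with $\sum_h\beta(hk)^2=1$ for $k\ge1$ and $\sum_h\beta(hk)^2\le1$ for all $k$. Here $h$ runs over $1,\frac12,\frac14,\dots$. Split $u\in W_\varepsilon(\delta)$ into the pieces $\beta(\pm hD_t)^2u$. A piece is nonzero only if $\varepsilon\le2\sqrt\delta\,h$, so (5.1) applies to every piece when $\delta$ is small.

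After multiplication by $\gamma$, the pieces have boundedly overlapping Fourier supports in time. Plancherel's theorem gives $\int_\Sigma|\gamma\nabla u|^2\le CE(u)$. Summing over time translates proves (a). ∎

## 6. Observability

We prove Theorems 1(b) and 2 together. Let $\mathcal Ou$ denote $n\cdot A_\varepsilon\nabla u|_\Gamma$ or $u_t|_\omega$, respectively. For small $\delta$ and $u\in W_\varepsilon(\delta)$,
$$\sup_{t_0}\int_{t_0}^{t_0+1}\|\mathcal Ou\|^2dt\le CE(u).\tag{6.1}$$
This is Theorem 1(a) in the first case and is immediate in the second. Given Propositions 7 and 8, we follow the usual scheme of [BLR, BDL1], keeping track of uniformity in $\varepsilon$.

Fix a smooth function $\zeta(t)$ that is positive on $(0,T_0)$ and zero elsewhere.

**Step 1: one frequency band.** There are $\eta_3,C>0$ such that
$$E(u)\le C\|\zeta\,\mathcal Ou\|^2\qquad\text{for }u\in V_{\varepsilon,h},\quad h\le\eta_3,\quad\varepsilon\le\eta_3h.\tag{6.2}$$
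Suppose not. Then there is a sequence with $h\to0$, $\varepsilon/h\to0$, $\|u\|_V=1$ and $\|\zeta h\mathcal Ou\|\to0$. Lemma 6 and Proposition 8 give (4.1). Let $\mu,\nu$ be the measures of Proposition 7. By (i), $\mu\ne0$. By (F3), its support contains a ray.

In the interior case, (i) shows that $\mu$ vanishes above $(0,T_0)\times\omega$. This contradicts GCC.

In the boundary case, the ray has a nondiffractive point above $(0,T_0)\times\Gamma$. By (iii), $\nu$ vanishes above that set. Near this point, (1.4) therefore says that $\mu$ is invariant under the flow of the $C^1$ vector field $H_p$. So $\operatorname{supp}\mu$ contains points outside $\overline\Omega$, a contradiction.

**Step 2: summing the bands.** Let $2\sqrt\delta\le\eta_3$ and $u\in W_\varepsilon(\delta)$. The kernel of $[\beta(\pm hD_t),\zeta]$ is bounded by $C\langle(t-t')/h\rangle^{-2}\langle t'\rangle^{-1}$. By Young's inequality and (6.1),
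$$\|[\beta(\pm hD_t),\zeta]\,\mathcal Ou\|^2\le Ch^2E(u).$$
Apply (6.2) to $\beta(hD_t)u$ and to the conjugate of $\beta(-hD_t)u$, and sum over $h\le h_1\le\eta_3$. This gives
$$\sum_{h\le h_1,\,\pm}E\big(\beta(\pm hD_t)u\big)\le C\|\zeta\mathcal Ou\|^2+Ch_1^2E(u).$$
The same sum over all $h$ equals $E(u)$. Fix $h_1$ so that $Ch_1^2\le\frac12$. The bands with $h>h_1$ contribute at most $C\sum_j(|c_j^+|^2+|c_j^-|^2)$. Since $k_j\ge1$, this is at most $C\|u\|^2_{L^2((0,1)\times\Omega)}$. Thus
$$E(u)\le C\int_0^{T_0}\|\mathcal Ou\|^2dt+C\|u\|^2_{L^2((0,1)\times\Omega)}.\tag{6.3}$$

**Step 3: uniqueness for the homogenized equation.** The coefficients $(\hat A,\hat\rho)$ themselves satisfy (H1) and (H2), and they do not depend on $\varepsilon$. Letting $\varepsilon\to0$ and using density, we obtain (6.1) and (6.3) for all finite-energy homogenized waves.

Let $\mathcal N$ be the space of such waves with $\mathcal Ou=0$ on $(0,T)$. By (6.3) and Rellich's theorem, $\mathcal N$ is finite-dimensional. Applying (6.3) to time difference quotients with step smaller than $T-T_0$ shows that $\partial_t\mathcal N\subset\mathcal N$.

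If $\mathcal N\neq\{0\}$, it therefore contains a wave $e^{ikt}\phi(x)$, where $k\neq0$ and $\phi$ is a Dirichlet eigenfunction. This $\phi$ vanishes on $\omega$, or has zero Cauchy data on $\Gamma$. Elliptic unique continuation gives $\phi=0$. Hence $\mathcal N=\{0\}$.

**Step 4: removing the last term of (6.3).** Suppose that $\varepsilon\to0$, $u_\varepsilon\in W_\varepsilon(\delta)$, $E(u_\varepsilon)=1$ and $\int_0^T\|\mathcal Ou_\varepsilon\|^2\to0$. A subsequence converges to some $u$, weakly in $H^1_{loc}(\mathbb R^{1+d})$ and strongly in $L^2_{loc}$. By (6.3), $u\ne0$.

For $\psi\in C_c^\infty(\mathbb R)$, apply (F1) to $\int\psi u_\varepsilon\,dt$. Its image under $L_\varepsilon$ in $\Omega$ is $-\rho_\varepsilon\int\psi''u_\varepsilon\,dt$, which is bounded in $L^2$. We obtain $A_\varepsilon\nabla u_\varepsilon\rightharpoonup\hat A\nabla u$. Hence
$$(\rho_\varepsilon\partial_t^2+L_\varepsilon)u_\varepsilon\to(\hat\rho\,\partial_t^2-\nabla\cdot\hat A\nabla)u\quad\text{in }\mathcal D'(\mathbb R^{1+d}).$$
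So $u$ is a finite-energy homogenized wave. These distributions are, up to sign, the conormal derivatives on $\Sigma$. Also $\partial_tu_\varepsilon\rightharpoonup\partial_tu$. In both cases $u\in\mathcal N$, a contradiction.

The observability inequality thus holds uniformly for $\varepsilon\le\varepsilon_0$, for some $\varepsilon_0>0$. Decrease $\delta$ below $\varepsilon_0^2$. Then $W_\varepsilon(\delta)=\{0\}$ for $\varepsilon>\varepsilon_0$, because $\lambda_j\ge1$. This proves Theorems 1(b) and 2. ∎

**Proof of Corollary 3.** (i) The mode $\alpha_j=\int\rho_\varepsilon v\phi_j$ satisfies $\alpha_j''+\lambda_j\alpha_j=\int_\Gamma f\,n\cdot A_\varepsilon\nabla\phi_j$. So the required final condition is equivalent to
$$\int_0^T\!\!\int_\Gamma f\,\mathcal Ou=\int\rho_\varepsilon v_0\,u_t(0)-\langle v_1,u(0)\rangle\qquad\text{for all }u\in W_\varepsilon(\delta).$$
By (1.1), the right side is a linear functional of $\mathcal Ou$ with norm at most $C(\|v_0\|_{L^2}+\|v_1\|_{H^{-1}})$. The Riesz representation theorem gives $f$.

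(ii) Apply Theorem 1 to $e^{ik_jt}\phi_j$.

(iii) We use a standard spectral window argument. Fix a small $\alpha\le\frac12$, and let $w=\sum c_j\phi_j$ contain only modes with $|k_j-k|\le\alpha$. The wave $u=\sum(ik_j)^{-1}c_je^{ik_jt}\phi_j$ satisfies $\|u_t-e^{ikt}w\|\le C\alpha T\|w\|$ on $(0,T)$. For small $\alpha$ and $\delta$, Theorem 2 gives $\|w\|\le C\|w\|_{L^2(\omega)}$.

Outside the window, $|\lambda_j-k^2|\ge\alpha k$. Hence every $v$ in the operator domain satisfies
$$\|v\|\le Ck^{-1}\|(L_\varepsilon-k^2\rho_\varepsilon)v\|_{L^2(\Omega)}+C\|v\|_{L^2(\omega)}.$$
If $(L_\varepsilon-k^2\rho_\varepsilon-ik1_\omega)v=F$ in $\Omega$, taking imaginary parts gives $k\|v\|_{L^2(\omega)}^2\le\|F\|\,\|v\|$. The two inequalities yield $\|v\|\le C\|F\|/k$. Invertibility follows from the Fredholm alternative. ∎

## 7. Optimality

We prove Theorem 1(c). The example is a standing wave packet at a band edge, the mechanism known in one dimension [ABR].

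Let $k^2>0$ be an antiperiodic eigenvalue of $-\psi''=k^2\rho\psi$ on $[0,1]$, with real eigenfunction $\psi$. This is a Mathieu equation, so the eigenvalue is simple by Ince's theorem [MW]. Since $\int_0^1\psi\psi'=0$, there is an antiperiodic $\psi_1$ with $-\psi_1''-k^2\rho\psi_1=2\psi'$.

For $0\ne\varphi\in C_c^\infty(\Omega)$, put
$$v=\varphi\,\psi(x_1/\varepsilon)+\varepsilon\,\partial_1\varphi\,\psi_1(x_1/\varepsilon),\qquad k_*=k/\varepsilon .$$
Then $\|v\|\ge c$ for small $\varepsilon$. In $(-\Delta-k_*^2\rho_\varepsilon)v$, the terms of order $\varepsilon^{-2}$ and $\varepsilon^{-1}$ cancel. Writing $v=\sum c_j\phi_j$, we get
$$\sum|c_j|^2(k_j^2-k_*^2)^2\le C.$$

Let $u=\sum_{k_j\le2k_*}c_je^{ik_jt}\phi_j\in W_\varepsilon(4k^2)$ and $w=u-e^{ik_*t}v$. For $k_j\le2k_*$ and $0\le t\le T$ we have
$$|e^{ik_jt}-e^{ik_*t}|\le T|k_j^2-k_*^2|/k_* .$$
For $k_j>2k_*$ we have $k_j^2\le\frac43(k_j^2-k_*^2)$. It follows that
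$$\|\nabla w(t)\|_{L^2(\Omega)}\le C,\qquad\|\Delta w(t)\|_{L^2(\Omega)}\le C/\varepsilon .$$

Since $v$ vanishes near $\partial\Omega$, the trace inequality and $H^2$ regularity give
$$\int_0^T\!\!\int_{\partial\Omega}|\nabla u|^2\le C\int_0^T\|w\|_{H^1(\Omega)}\|w\|_{H^2(\Omega)}\,dt\le C/\varepsilon .$$
On the other hand, $E(u)^{1/2}\ge\|\nabla v\|-C\ge c/\varepsilon$. The ratio of observation to energy is therefore $O(\varepsilon)$. This proves (c) with $\delta_*=4k^2$. ∎

## References

[AM] G. Alberti, S. Müller, *A new approach to variational problems with multiple scales*, Comm. Pure Appl. Math. 54 (2001).

[ABR] M. Avellaneda, C. Bardos, J. Rauch, *Contrôlabilité exacte, homogénéisation et localisation d'ondes dans un milieu non-homogène*, Asymptotic Anal. 5 (1992).

[AL] M. Avellaneda, F.-H. Lin, *Compactness methods in the theory of homogenization*, Comm. Pure Appl. Math. 40 (1987).

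[BLR] C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992).

[BS] M. Sh. Birman, T. A. Suslina, *Second order periodic differential operators. Threshold properties and homogenization*, St. Petersburg Math. J. 15 (2004).

[Bo] D. Borisov, *Asymptotics for the solutions of elliptic systems with fast oscillating coefficients*, arXiv preprint (2006).

[BDL1] N. Burq, B. Dehman, J. Le Rousseau, *Measure and continuous vector field at a boundary I: propagation equations and wave observability*, arXiv:2407.02255.

[BDL2] N. Burq, B. Dehman, J. Le Rousseau, *Measure and continuous vector field at a boundary II: geodesics and support propagation*, arXiv:2407.02259.

[C] C. Castro, *Boundary controllability of the one-dimensional wave equation with rapidly oscillating density*, Asymptotic Anal. 20 (1999).

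[CZ] C. Castro, E. Zuazua, *Low frequency asymptotic analysis of a string with rapidly oscillating density*, SIAM J. Appl. Math. 60 (2000).

[GWW] J. Geng, S. Wang, W. Wang, *Uniform boundary observability for periodic waves, I: up to the $\varepsilon^{-1}$ eigenvalue scale*, arXiv:2610.33547.

[GL] P. Gérard, É. Leichtnam, *Ergodic properties of eigenfunctions for the Dirichlet problem*, Duke Math. J. 71 (1993).

[HZ] Z. Huang, J. Zhuge, *Uniform boundary observability for periodic wave equations with low frequency exponent $4/3$*, arXiv:2611.04661.

[KLS] C. Kenig, F. Lin, Z. Shen, *Estimates of eigenvalues and eigenfunctions in periodic homogenization*, J. Eur. Math. Soc. 15 (2013).

[KS] C. Kenig, Z. Shen, *Layer potential methods for elliptic homogenization problems*, Comm. Pure Appl. Math. 64 (2011).

[Le] G. Lebeau, *The wave equation with oscillating density: observability at low frequency*, ESAIM Control Optim. Calc. Var. 5 (2000), 219–258.

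[LS] F. Lin, Z. Shen, *Uniform boundary controllability and homogenization of wave equations*, J. Eur. Math. Soc. 24 (2022), arXiv:1904.12172; and its erratum.

[Li] J.-L. Lions, *Exact controllability, stabilization and perturbations for distributed systems*, SIAM Rev. 30 (1988).

[MW] W. Magnus, S. Winkler, *Hill's Equation*, Interscience, 1966.

[MT] F. Murat, L. Tartar, *H-convergence*, in Topics in the Mathematical Modelling of Composite Materials, Birkhäuser, 1997.

[NSX] W. Niu, Z. Shen, Y. Xu, *Quantitative estimates in reiterated homogenization*, J. Funct. Anal. 279 (2020), arXiv:1909.09513.
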